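# The asymptotic Betti table of a projective variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic graded Betti numbers of a smooth complex projective variety under increasingly positive embeddings. After normalization, the Betti table converges to an explicit pure table that depends only on the dimension. The dominant row changes at the zeros of an Eulerian polynomial, and away from these transitions we compute the normalized Betti numbers up to an exponentially small error. We also prove the Gaussian conjecture of Ein, Erman and Lazarsfeld for the middle row of every odd-dimensional variety, and give counterexamples to it in every dimension at least four.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n\ge2$. Fix an ample divisor $A$ and arbitrary divisors $B,D$. For $d\gg0$ put
$$L=dA+D,\qquad V=H^0(X,L),\qquad v=\dim V\sim L^n/n!,$$
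$$R=\bigoplus_i H^0(X,B+iL),\qquad K_{p,q}=\operatorname{Tor}_p^{\operatorname{Sym}V}(R,\mathbb C)_{p+q},\qquad k_{p,q}=\dim K_{p,q}.$$
For $B=0$, the $k_{p,q}$ are the graded Betti numbers of $X\subset\mathbb P^{v-1}$.

### Previous results

Ein and Lazarsfeld [EL] proved that for each $1\le q\le n$, the group $K_{p,q}$ is nonzero for almost all $p$. Park [P1, P2] proved their asymptotic vanishing conjecture and determined the asymptotic shape of the nonvanishing range.

Problems 7.3 and 7.4 of [EL] ask for the asymptotics of the numbers $k_{p,q}$ and for the position of the Betti table in the Boij–Söderberg cone. Ein, Erman and Lazarsfeld proposed the following.

**Gaussian conjecture** [EEL, Conjecture B]. *Let $B=0$ and $1\le q\le n$. There is a function $F_q(d)$ such that $F_q(d)\,k_{p_d,q}\to\exp(-a^2/2)$ whenever $(2p_d-v)/\sqrt v\to a$.*

For curves, the conjecture was proved in [EEL], and Erman [E1] showed that the Betti table is asymptotically pure. See [LLP] for recent exact formulas. There are related results for secant varieties of curves [T], for Hirzebruch surfaces in a semiample regime [Br], and for random flag complexes [EY].

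For $n\ge2$, the best general estimates that I know are Erman's [E2]. They determine the column sums $\sum_qk_{p,q}$ up to a factor polynomial in $d$ and do not separate the rows. For individual rows there are exponential lower bounds [CR]. To my knowledge, neither the leading term of $k_{p,q}$ for $p$ proportional to $v$ nor the Gaussian conjecture was known for any variety of dimension at least two.

### New results

Define
$$\Phi_n(t)=\Big(t(1-t)\frac d{dt}\Big)^n t .$$
Thus $\Phi_2=t(1-t)(1-2t)$ and $\Phi_3=t(1-t)(1-6t+6t^2)$. By Rolle's theorem, $\Phi_n$ has $n+1$ simple zeros
$$0=t_0<t_1<\dots<t_n=1.$$
Let $\phi_q$ equal $|\Phi_n|$ on $[t_{q-1},t_q]$ and $0$ elsewhere.

**Theorem A.** *For $1\le q\le n$, uniformly in $0\le p\le v-q$,*
$$k_{p,q}=v\binom v{p+q}\left(\phi_q\Big(\frac{p+q}v\Big)+O\Big(\sqrt{\tfrac{\log d}{d}}\Big)\right).$$

So although all $n$ rows are nonzero almost everywhere, a single row dominates almost every column. On a surface, the first half of the resolution is almost entirely of weight one and the second half of weight two. On a threefold, the weight changes at $p/v=(3\pm\sqrt3)/6$.

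Away from the transitions we obtain much more. For $0\le\ell\le v$ put
$$t=\frac\ell v,\qquad \kappa_q(\ell)=\frac{k_{\ell-q,q}}{\binom v\ell},\qquad \chi(\ell)=\binom v\ell^{-1}\sum_{i\ge0}(-1)^i\binom v{\ell-i}h^0(B+iL).$$

**Theorem B.** *Fix $\delta>0$ and $1\le q\le n$. There is $c>0$ such that, uniformly for $t_{q-1}+\delta\le t\le t_q-\delta$, the following hold up to errors $O(\exp(-cd))$:*

- *$\kappa_j(\ell)=h^{j-1}(X,B)$ for $2\le j<q$;*
- *$\kappa_j(\ell)=0$ for all other $j\ne q$;*
- *$(-1)^q\kappa_q(\ell)=\chi(\ell)-\sum_{j=2}^{q-1}(-1)^jh^{j-1}(X,B)$.*

By [ES, BS], the Betti table of $R$ is a positive combination of pure tables of length at least $\operatorname{codim}X=v-n-1$. All degrees that occur lie in $\{0,\dots,v\}$. A pure table of minimal length is therefore specified by the degrees $u_0<\dots<u_n$ that it omits. Normalize these tables to have multiplicity one, so that their coefficients sum to $L^n$. Dividing the coefficients by $L^n$ gives a probability measure $\mu_d$ on the points $(u_0/v,\dots,u_n/v)$.

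**Theorem C.** *For any choice of decompositions, $\mu_d$ converges weakly to the point mass at $(t_0,\dots,t_n)$. The longer pure tables contribute $o\big(v\binom v\ell\big)$ in degree $\ell$. Moreover, if $\tan x=\sum\tau_nx^n$, then*
$$\sum_{p,q}k_{p,q}=(\tau_n+o(1))\cdot\deg X\cdot2^{\operatorname{codim}X}.$$

**Theorem D.**

1. *The Gaussian conjecture holds if $n$ is odd and $q=(n+1)/2$. It also holds if $2\le q<n/2$ and $H^{q-1}(X,\mathcal O_X)\neq0$.*
2. *It fails for $q=1$ on $Y\times(\mathbb P^1)^{n-3}$, for every smooth projective threefold $Y$ and every $n\ge4$. It also fails for $q=1$ on the Veronese embeddings of $\mathbb P^n$, for every $n\ge10$.*

Where $\phi_q$ vanishes, Theorem A gives only an upper bound. In particular, the Gaussian conjecture for surfaces, which concerns the transition point $t_1=1/2$, remains open.

### Method

We construct a long pure complex $F$ over a polynomial ring in $n+1$ variables whose homology lies in prescribed degrees. We pull it back to $X$ and tensor it with the Koszul complex of $V$. If the differentials of $F$ have degree slightly larger than $L$, the Koszul complex splits off from this product. This bounds $k_{p,q}$ in terms of the ratio of the last and first ranks of $F$. These ranks are Toeplitz determinants, whose growth is governed by the Eulerian polynomial.

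Throughout, $d$ is large. The letters $c,C$ denote positive constants that may change from line to line and depend only on the fixed data.

## 2. Preliminaries

### The Eulerian polynomial

Define $E_n$, of degree $n-1$, by $\sum_{i\ge0}(i+1)^nz^i=E_n(z)/(1-z)^{n+1}$. Put $s=t/(1-t)$ and $s_i=t_i/(1-t_i)$. We have $t(1-t)\,d/dt=s\,d/ds$ and $t=-\sum_{i\ge1}(-s)^i$. Hence
$$\Phi_n(t)=(1-t)^{n+1}sE_n(-s),\qquad E_n(z)=\prod_{i=1}^{n-1}(1+z/s_i).\tag{1}$$
Induction gives $\Phi_n(1-t)=\pm\Phi_n(t)$, so $t_{n-i}=1-t_i$. Also $|\Phi_n(t)|=n!\prod_i|t-t_i|$, and $\Phi_n$ has sign $(-1)^{q-1}$ on $(t_{q-1},t_q)$.

**Lemma 2.1.** *Uniformly in $\ell$, we have $\sum_q(-1)^q\kappa_q(\ell)=\chi(\ell)=-v\,(\Phi_n(t)+O(1/d))$.*

*Proof.* The first equality is the Euler characteristic of the Koszul complex in degree $\ell$.

For each fixed $i\ge0$ we have $h^0(B+iL)=vi^n+O(v/d)$. Thus $Q(z)=(1-z)^{n+1}\sum_ih^0(B+iL)z^i$, a polynomial of degree at most $n+1$, equals $v\,zE_n(z)+O(v/d)$ coefficientwise. Now $\binom v\ell\chi(\ell)$ is the coefficient of $z^\ell$ in $(1+z)^{v-n-1}Q(-z)$, and
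$$\binom{v-n-1}{\ell-i}\Big/\binom v\ell=t^i(1-t)^{n+1-i}+O(1/v)\qquad(0\le i\le n+1).$$
Apply (1). ∎

### The kernel bundle

Let $M=\ker(V\otimes\mathcal O_X\to\mathcal O_X(L))$. The exact sequences
$$0\to\Lambda^\ell M\to\Lambda^\ell V\otimes\mathcal O_X\to\Lambda^{\ell-1}M(L)\to0\tag{2}$$
give the standard descriptions [EL, §3]
$$\begin{gathered}K_{\ell,0}=H^0(\Lambda^\ell M(B)),\qquad K_{\ell-1,1}\subseteq H^1(\Lambda^\ell M(B)),\\ K_{\ell-q,q}=H^{q-1}(\Lambda^{\ell-1}M(B+L))\quad(q\ge2).\end{gathered}\tag{3}$$
Here twists are applied after exterior powers. In particular, $K_{\ell-q,q}=0$ unless $0\le q\le n+1$ and $0\le\ell\le v$.

Put $B'=K_X-B$, and write $K',\kappa'$ for the invariants of $B'$. Since $M$ has rank $v-1$ and determinant $\mathcal O(-L)$, Serre duality gives
$$H^i(\Lambda^{\ell-1}M(B+L))^*=H^{n-i}(\Lambda^{v-\ell}M(B')),\tag{4}$$
and likewise with $B$ and $B'$ exchanged. Thus $\kappa_{n+1}(\ell)=\kappa_0'(v-\ell)$.

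Clearly $\kappa_0\le h^0(B)$. Green's vanishing theorem [G, 3.a.1] says that $K_{\ell,0}=0$ for $\ell\ge h^0(B)$. Therefore
$$\kappa_0,\kappa_{n+1}=O(1),\quad\text{and both vanish for } C\le\ell\le v-C.\tag{5}$$

### Densities

We use a linear version of an inequality of Bollobás and Thomason [BT].

**Lemma 2.2.** *Let $T$ be a finite-dimensional vector space, and let $N\subseteq\Lambda V\otimes T$ be a graded subspace stable under contraction by $V^*$. Put $\rho_j=\dim N_j/\binom vj$. Then $\rho_i\ge\max(\rho_j,\rho_j^{\,i/j})$ for $1\le i\le j\le v$.*

*Proof.* The dual of $N$ is a quotient of the free $\Lambda V^*$-module $\Lambda V^*\otimes T^*$. Passing to an initial module, $\dim N_j$ becomes the total number of $j$-element faces in a finite collection of simplicial complexes on $v$ vertices.

Suppose one of these complexes has $\binom xj$ such faces, with $x$ real and $j\le x\le v$. By Lovász's form of the Kruskal–Katona theorem, it has at least $\binom xi$ faces of size $i$. The factors of $\binom xj/\binom vj=\prod_{a<j}\frac{x-a}{v-a}$ are nonincreasing and at most $1$. This proves both inequalities for one complex. Sum over the complexes, using the subadditivity of $x\mapsto x^{i/j}$. ∎

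**Lemma 2.3.** *If $t$ stays in a compact subset of $(0,1)$, then $\kappa_q(\ell+1)-\kappa_q(\ell)=O(1)$.*

*Proof.* Let $\zeta_q(p)$ and $\beta_q(p)$ be the dimensions of the spaces of Koszul cycles and boundaries in $\Lambda^pV\otimes R_q$, divided by $\binom vp$. Both are $O(v)$, and both are nonincreasing in $p$ by Lemma 2.2.

With $\sigma_p=p/(v-p+1)$, rank–nullity gives $\zeta_q(p)+\sigma_p\beta_{q+1}(p-1)=\dim R_q$. Subtracting consecutive instances,
$$[\zeta_q(p)-\zeta_q(p+1)]+\sigma_p[\beta_{q+1}(p-1)-\beta_{q+1}(p)]=(\sigma_{p+1}-\sigma_p)\beta_{q+1}(p)=O(1).$$
Both brackets are nonnegative, so each is $O(1)$. Hence $k_{p,q}/\binom vp=\zeta_q(p)-\beta_q(p)$ has increments $O(1)$. Finally, $\binom vp/\binom v{p+q}$ is bounded and has increments $O(1/v)$. ∎

## 3. Pure complexes with prescribed homology

Let $S=\mathbb C[x_0,\dots,x_n]$ and $h(w)=\dim S_w$, so $h(w)=0$ for $w<0$. The next construction is in the spirit of the equivariant pure resolutions of Eisenbud, Fløystad and Weyman [EFW]. See also [SV] for the link between Jacobi–Trudi determinants and pure resolutions.

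**Proposition 3.1.** *Given integers $a_1<\dots<a_m$ and $b_0<\dots<b_m$, there is a complex of graded free $S$-modules $F_0\leftarrow\dots\leftarrow F_m$ with*
$$F_j=S(-b_j)^{f_j},\qquad f_j=\det\big(h(a_i-b_k)\big)_{1\le i\le m,\ k\ne j},$$
*such that $H_j(F)_w=0$ unless $a_j<w<a_{j+1}$. Here $a_0=-\infty$ and $a_{m+1}=+\infty$.*

*Proof.* Label the irreducible representation of $GL_{m+1}$ of highest weight $(\lambda_0,\dots,\lambda_m)$ by the set $\mathbf c=\{\lambda_i-i\}$, and call it $W_{\mathbf c}$. Label the irreducible representation of $GL_m$ of highest weight $(\nu_1,\dots,\nu_m)$ by $\mathbf c'=\{\nu_i-i\}$, and call it $W'_{\mathbf c'}$.

Let $\mathfrak n$ be spanned by the matrix units $E_{01},\dots,E_{0m}$. It is the nilradical of a parabolic with Levi factor $GL_1\times GL_m$. In this case Kostant's theorem [K] states that, for $\mathbf c=\{c_0<\dots<c_m\}$,
$$H^{m-j}(\mathfrak n,W_{\mathbf c})=W'_{\mathbf c\setminus\{c_j\}},\quad\text{with $GL_1$ acting by weight }c_j.\tag{6}$$

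Write $\mathbb C^{m+1}=\mathbb C\epsilon_0\oplus\mathbb C^m$, and consider
$$T=\operatorname{Sym}(S_1\otimes\mathbb C^{m+1})=S\otimes T',\qquad T'=\operatorname{Sym}(S_1\otimes\mathbb C^m).$$
The algebra $\mathfrak n$ kills $\epsilon_0$ and maps $\mathbb C^m$ into $\mathbb C\epsilon_0$. So it acts $S$-linearly on $T$, and acts trivially on $T/S_+T=T'$.

Put $\mathbf a=\{a_i\}$ and $\mathbf b=\{b_j\}$. The Chevalley–Eilenberg differential makes
$$\widetilde F_j=\operatorname{Hom}_{GL_m}\big(W'_{\mathbf a},\ \Lambda^{m-j}\mathfrak n^*\otimes W_{\mathbf b}\otimes T\big)$$
a complex of free $S$-modules, graded by $GL_1$-weight. Its terms have finite rank, because the centre of $GL_m$ bounds the degrees of $T'$ that can contribute.

The representation $W_{\mathbf b}\otimes T$ is a direct sum of representations $W_{\mathbf c}$. By (6), such a summand contributes to $H_j(\widetilde F)_w$ only if $\mathbf c=\mathbf a\sqcup\{w\}$ and $w=c_j$. This forces $a_j<w<a_{j+1}$.

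Again by (6),
$$H_j(\widetilde F\otimes_S\mathbb C)=\operatorname{Hom}_{GL_m}\big(W'_{\mathbf a},\,W'_{\mathbf b\setminus\{b_j\}}\otimes T'\big),$$
concentrated in degree $b_j$. By Weyl's character formula, its dimension is the coefficient of $\prod_i z_i^{a_i}$ in $\det(z_i^{b_k})_{k\ne j}\prod_i(1-z_i)^{-n-1}$. That coefficient is $f_j$. Take $F$ to be the minimal complex homotopy equivalent to $\widetilde F$. ∎

**Proposition 3.2.** *There are $\eta_0,C>0$, depending only on $n$, with the following property. Let $2\le q\le n$, let $e,m\ge1$ be integers, and let $y=(q-\eta)e$ be an integer with $0<\eta\le\eta_0$. Then there is a complex $F$ with $F_j=S(-je)^{f_j}$ for $0\le j\le m$ such that*

1. *$H_j(F)_w=0$ whenever $j<m$ and $w\ge y+je$;*
2. *$f_0>0$ and $f_m/f_0\le C\,s_{q-1}^{-m}\exp(C\eta m)$.*

*Proof.* Apply Proposition 3.1 with $b_j=je$ and $a_i=y+(i-1)e$. This gives (1) of the statement.

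Take $\eta_0\le1$ and put $b=(1-\eta)e$, an integer in $[0,e)$. Let $g_i=h(b+ie)$, so that $g_i=0$ for $i<0$. Then
$$f_0=\Delta_{q-2},\qquad f_m=\Delta_{q-1},\qquad\text{where }\Delta_k=\det(g_{k+i-j})_{1\le i,j\le m}.$$

*Factoring the generating function.* Write $\sum g_iz^i=P(z)/(1-z)^{n+1}$, with $\deg P\le n$. The coefficients of $P$ are nonnegative, since they are the dimensions of $S/(x_0^e,\dots,x_n^e)$ in degrees $b+ie$.

As $\eta\ge1/e$, we have $n!\,g_i/e^n=(i+1)^n+O(\eta)$ for $0\le i\le n$. By equation (1), the real monic polynomial $z^nP(-1/z)/g_0$ is therefore within $O(\eta)$ of $z\prod_{i=1}^{n-1}(z-1/s_i)$. The latter has simple real roots. So for $\eta_0$ small,
$$P(z)=g_0\prod_{i=1}^n(1+\alpha_iz),\qquad \alpha_i=1/s_i+O(\eta)\ \ (i<n),\qquad\alpha_n=O(\eta),$$
with all $\alpha_i$ real. Since $P$ has no positive root, $\alpha_1>\dots>\alpha_n\ge0$. The gaps between the $\alpha_i$ are bounded below.

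*Estimating the determinants.* Let $0\le k\le n-1$, and let $\lambda=(k^m)$ be the rectangle with $m$ rows and $k$ columns. The Jacobi–Trudi identity and the coproduct formula for Schur functions [M, I.3 and I.5] give
$$\Delta_k/g_0^m=\sum_{\mu\subseteq\lambda}\mathsf s_{\mu'}(\alpha_1,\dots,\alpha_n)\,\mathsf s_{\lambda/\mu}(1^{n+1}),$$
where $\mu'$ is the conjugate partition. All terms are nonnegative, and the term $\mu=\lambda$ is at least $(\alpha_1\cdots\alpha_k)^m$.

A term vanishes unless $\lambda/\mu$ lies in the last $n+1$ rows of $\lambda$. Hence the number of nonzero terms and the factors $\mathsf s_{\lambda/\mu}(1^{n+1})$ are bounded in terms of $n$. For these terms, $m-n-1\le\mu_i'\le m$ for $i\le k$. The bialternant formula then gives
$$\mathsf s_{\mu'}(\alpha)\le\frac{n!\,\prod_i\alpha_i^{\mu_i'+n-i}}{\prod_{i<j}(\alpha_i-\alpha_j)}\le C(\alpha_1\cdots\alpha_k)^m.$$
Thus $1\le\Delta_k/(g_0\alpha_1\cdots\alpha_k)^m\le C$. It follows that $f_0>0$ and $f_m/f_0\le C\alpha_{q-1}^m$, which proves the second assertion. ∎

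## 4. The main estimate

Fix a very ample multiple $H=kA$ and a finite morphism $\pi:X\to\mathbb P^n$ with $\pi^*\mathcal O(1)=\mathcal O(H)$. For a constant $e_0$, put
$$e=\lceil d/k\rceil+e_0,\qquad G=eH-L.$$
As $d$ varies, $G$ takes only finitely many values.

**Lemma 4.1.** *There are positive integers $e_0$ and $r$ such that, for $d\gg0$:*

1. *$H^0(X,G)\ne0$;*
2. *$H^1(X,\Lambda^jM(jG))=0$ for every $j\ge1$;*
3. *for every $l\ge1$, the $S$-module $N_l=\bigoplus_wH^0(X,B-lG+wH)$ has Castelnuovo–Mumford regularity at most $rl$.*

*Proof.* On $X\times X$, choose an exact sequence $\mathcal Q_n\to\dots\to\mathcal Q_0\to\mathcal I_\Delta\to0$, where $\mathcal Q_i$ is a sum of copies of $\mathcal O(-a_iH)\boxtimes\mathcal O(-a_iH)$ and $0\le a_i\le a$. Tensor with $\mathrm{pr}_2^*\mathcal O(L)$ and push forward by $\mathrm{pr}_1$. By relative Serre vanishing, for $d\gg0$ we obtain an exact sequence
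$$\mathcal P_n\to\dots\to\mathcal P_0\to M\to0,$$
where $\mathcal P_i$ is a sum of copies of $\mathcal O(-a_iH)$.

Adjoin the kernel on the left to get a locally free resolution $\mathcal P$. Then $\mathcal P^{\otimes j}$ resolves $M^{\otimes j}$. Its terms in homological degrees at most $n$ are sums of bundles $\mathcal O(-bH)$ with $b\le ja$.

Choose $e_0$ so that $H^0(G)\neq0$ and both $G-aH$ and $G-aH-K_X$ are ample, for every value of $G$. By Kodaira vanishing, the bundles $\mathcal O(jG-bH)$ with $b\le ja$ have no higher cohomology. Hence $H^1(M^{\otimes j}(jG))=0$. Since $\Lambda^jM$ is a direct summand of $M^{\otimes j}$, the second assertion follows.

Finally choose $r$ so that $rH-G$ and $B-K_X+(r-n)H-G$ are ample, for every value of $G$. Kodaira vanishing gives $H^i(B-lG+wH)=0$ for $i>0$ and $w\ge rl-n$. Since $N_l$ is the full module of sections of the vector bundle $\pi_*\mathcal O(B-lG)$, the third assertion follows. ∎

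**Proposition 4.2.** *There are $c_0,C,C_1>0$ such that, for $2\le q\le n$, all $p$, and all integers $0\le m\le c_0d$,*
$$k_{p,q}\le Cv\,s_{q-1}^{-m}\exp(C_1m^2/d)\binom v{p-m}.$$

*Proof.* For $m=0$, use $k_{p,q}\le\binom vp\dim R_q$. Suppose $m\ge1$, and put $y=qe-r(q+m)$. Then $\eta=r(q+m)/e=O(m/d)$, so Proposition 3.2 applies if $c_0$ is small. Let $F$ be the resulting complex. Pulling back its sheafification by $\pi$ gives a complex $\mathcal F$ with $\mathcal F_j=\mathcal O(-jeH)^{f_j}$. It suffices to prove
$$f_0\,k_{p,q}\le f_m\binom v{p-m}\,h^0(B+qL).\tag{7}$$

*Step 1: splitting off the Koszul complex.* Let $\mathcal K$ be the exact Koszul complex with $\mathcal K_i=\Lambda^iV\otimes\mathcal O(-iL)$. It is a differential graded algebra, with cycle sheaves $\mathcal Z_i=\Lambda^iM(-iL)$.

We extend the identity $\mathcal F_0=\mathcal K_0^{f_0}$ to a chain map $\varphi:\mathcal F\to\mathcal K^{f_0}$. Suppose $\varphi_0,\dots,\varphi_{j-1}$ are constructed. Then $\varphi_{j-1}\partial$ maps $\mathcal F_j$ into $\mathcal Z_{j-1}^{f_0}$. The obstruction to lifting it to $\mathcal K_j^{f_0}$ lies in
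$$\operatorname{Ext}^1(\mathcal F_j,\mathcal Z_j^{f_0})=H^1(\Lambda^jM(jG))^{f_0f_j},$$
which is zero by Lemma 4.1. So $\varphi$ exists. The composite
$$\mathcal K^{f_0}=\mathcal F_0\otimes\mathcal K\longrightarrow\mathcal F\otimes\mathcal K\xrightarrow{\ \varphi\otimes1\ }\mathcal K^{f_0}\otimes\mathcal K\xrightarrow{\ \text{multiply}\ }\mathcal K^{f_0}$$
is the identity. Hence $\mathcal K^{f_0}$ is a direct summand of the complex $\mathcal F\otimes\mathcal K$.

*Step 2: taking sections.* Twist by $B+(p+q)L$, take global sections, and take homology in degree $p$. The summand contributes $K_{p,q}^{f_0}$. Computing the homology of the double complex in the $\mathcal F$ direction first, we find
$$f_0\,k_{p,q}\le\sum_{j=0}^m\binom v{p-j}\dim H_j\,\Gamma\big(\mathcal F(B+(q+j)L)\big).\tag{8}$$

*Step 3: only the last term survives.* Let $j<m$ and $l=q+j$. Since $B+lL=B-lG+leH$, we have
$$\Gamma(\mathcal F(B+lL))=(F\otimes_SN_l)_{le}.$$
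Let $P_\bullet$ be the minimal free resolution of $N_l$. By Lemma 4.1, $P_i$ is generated in degrees at most $rl+i$. The module $H_j(F\otimes N_l)$ is filtered by subquotients of $H_{j-i}(F)\otimes_SP_i$ for $0\le i\le j$. By Proposition 3.2, the $i$th of these vanishes in all degrees at least $y+(j-i)e+rl+i$. But
$$y+(j-i)e+rl+i\ \le\ y+je+r(q+m)\ =\ le.$$
So all terms of (8) with $j<m$ vanish.

The homology in the term $j=m$ has dimension at most
$$h^0(\mathcal F_m(B+(q+m)L))=f_m\,h^0(B+qL-mG)\le f_m\,h^0(B+qL).$$
This proves (7). ∎

**Proposition 4.3.** *There are $c,C>0$ such that the following hold for every $\delta\ge0$, with $\varepsilon=Cv\exp(-c\delta^2d)$.*

- (a) *If $2\le q\le n$ and $t\le t_{q-1}-\delta$, then $\kappa_q(\ell)\le\varepsilon$.*
- (b) *If $2\le q\le n-1$ and $t\ge t_q+\delta$, then $|\kappa_q(\ell)-h^{q-1}(B)|\le\varepsilon$.*
- (c) *If $t\ge t_1+\delta$, then $\kappa_1(\ell)\le\varepsilon$.*

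*Proof.* (a) We have $\binom v{\ell-q-m}\le s^{q+m}\binom v\ell$. Since the derivative of $\log s$ with respect to $t$ is at least $4$, we also have $s\le s_{q-1}\exp(-4\delta)$. Proposition 4.2 gives
$$\kappa_q(\ell)\le Cv\exp(-4\delta m+C_1m^2/d).$$
Take $m=\lfloor c_1\delta d\rfloor$ with $c_1=\min(c_0,1/C_1)$. The exponent is then at most $3-3c_1\delta^2d$.

(b) Put $q'=n+1-q$ and $\ell'=v-\ell$. By (3) and (4), $K_{\ell-q,q}^*=H^{q'}(\Lambda^{\ell'}M(B'))$. The cohomology sequence of (2), twisted by $B'$, reads
$$K'_{\ell'-q',q'}\to K_{\ell-q,q}^*\to\Lambda^{\ell'}V\otimes H^{q'}(B')\to K'_{\ell'-q'-1,q'+1}.$$
Here $2\le q'\le n-1$ and $\ell'/v\le t_{q'-1}-\delta$. So (a), applied to $B'$, bounds both outer terms. Finally, $h^{q'}(B')=h^{q-1}(B)$.

(c) By (3) and (4), $K_{\ell-1,1}$ embeds in the dual of $H^{n-1}(\Lambda^{v-\ell-1}M(B'+L))$. Thus $\kappa_1(\ell)\le\kappa_n'(v-\ell)$, and (a) applies. ∎

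## 5. Proofs of Theorems A, B, C and D(1)

**Proof of Theorem B.** Proposition 4.3 and (5) give the assertions for $j\ne q$. The first equality of Lemma 2.1 then gives $\kappa_q$. ∎

**Proof of Theorem A.** Let $\delta=C\sqrt{\log d/d}$, with $C$ large enough that $\varepsilon\le1$ in Proposition 4.3.

Suppose $t\in[t_{q-1},t_q]$ has distance at least $\delta$ from $t_1,\dots,t_{n-1}$. By Proposition 4.3 and (5), $\kappa_j(\ell)=O(1)$ for all $j\ne q$. Lemma 2.1 gives $\kappa_q(\ell)/v=|\Phi_n(t)|+O(1/d)$. This proves the theorem for all rows at such $t$.

Every remaining $t$ is within $O(\delta)$ of a value just treated, and stays away from $0$ and $1$. There $\kappa_j/v$ is uniformly Lipschitz in $t$ by Lemma 2.3. Since $\phi_j$ is also Lipschitz, the error is $O(\delta)$. ∎

**Proof of Theorem C.** Consider the pure table of multiplicity one that omits $u_0,\dots,u_n$. By the Herzog–Kühl formula, its entry in degree $\ell$ is
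$$\binom v\ell\,\frac{\prod_i|\ell-u_i|}{v(v-1)\cdots(v-n)}.\tag{9}$$
This entry lies in row $\#\{i:u_i<\ell\}$.

For $0\le\xi_0\le\dots\le\xi_n\le1$, define $\psi_j(t,\xi)$ to be $\prod_i|t-\xi_i|$ if exactly $j$ of the $\xi_i$ are less than $t$, and $0$ otherwise. This function is continuous. By (9),
$$\kappa_j(\ell)\ge L^n\int\psi_j(\ell/v,\xi)\,d\mu_d(\xi).$$

Let $\mu$ be a weak subsequential limit of the $\mu_d$, and let $\xi$ lie in its support. Theorem A and (5) imply that $\psi_j(t,\xi)=0$ whenever $t\in(t_{q-1},t_q)$ and $j\ne q$. So all but finitely many points of $(t_{q-1},t_q)$ lie in $(\xi_{q-1},\xi_q)$. Hence $\xi_{q-1}\le t_{q-1}$ and $\xi_q\ge t_q$ for every $1\le q\le n$. This forces $\xi=(t_0,\dots,t_n)$, and convergence follows by compactness.

Consequently the tables of minimal length contribute $v\binom v\ell\big(n!\prod_i|t-t_i|+o(1)\big)$ in degree $\ell$. By Theorem A, this is the whole table up to $o\big(v\binom v\ell\big)$.

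Summing Theorem A over the binomial distribution gives $\sum k_{p,q}=v2^v(|\Phi_n(1/2)|+o(1))$. The substitution $t=(1+\tanh(x/2))/2$ turns $t(1-t)\,d/dt$ into $d/dx$. Thus $|\Phi_n(1/2)|=n!\,\tau_n/2^{n+1}$, which gives the last formula. ∎

**Proof of Theorem D(1).** If $(2p-v)/\sqrt v\to a$, then
$$\binom v{p+q}\sim2^v\sqrt{2/(\pi v)}\,\exp(-a^2/2).$$
If $n$ is odd and $q=(n+1)/2$, symmetry gives $t_{q-1}<1/2<t_q$. Then $\kappa_q(p+q)\sim v\,|\Phi_n(1/2)|$ by Theorem A. If $2\le q<n/2$, then $t_q<1/2$, and $\kappa_q(p+q)\to h^{q-1}(\mathcal O_X)$ by Proposition 4.3(b). In both cases the factor is nonzero and independent of $a$. ∎

## 6. Counterexamples to the Gaussian conjecture

Now let $B=0$, and put
$$\theta(X)=2^{-v}\sum_pk_{p,1}.$$
We show that if $\theta$ decays fast enough, the first row cannot be Gaussian about $v/2$. We then amplify the decay given by Proposition 4.3.

Let $Z=\ker(\Lambda V\otimes V\to\Lambda V\otimes R_2)$ be the space of Koszul cycles of weight one. Let $\partial$ be the Koszul differential on $\Lambda V\otimes\operatorname{Sym}V$, and set
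$$N(X)=\partial Z\subseteq\Lambda V\otimes\operatorname{Sym}^2V.$$
Exactness of the latter Koszul complex gives $N(X)_{p-1}\cong K_{p,1}$. The subspace $N(X)$ is stable under contraction.

**Lemma 6.1.** *If $\theta(X)\le\exp(-c\sqrt v)$ for $d\gg0$, then the Gaussian conjecture fails for $q=1$.*

*Proof.* Let $\rho_j=k_{j+1,1}/\binom vj$, and take $j=\lfloor v/2\rfloor$ and $i=j-\lfloor\sqrt v\rfloor$. The conjecture would imply $\rho_j>0$ and $\rho_i/\rho_j\to1$. But $\rho_j\le(v+1)\theta(X)\le\exp(-c'\sqrt v)$ for some $c'>0$. Lemma 2.2 therefore gives
$$\rho_i/\rho_j\ge\rho_j^{-(j-i)/j}\ge\exp(c')>1.\qquad∎$$

We need a restriction property of $N(X)$. Let $f:Y\to X$ be a morphism, and put $U=H^0(Y,f^*L)$. Write $V=V_0\oplus V_1$ with $V_0=\ker(V\to U)$. This embeds $\Lambda V$ in $\Lambda V_0\otimes\Lambda U$. Restriction commutes with the Koszul differentials, where $\Lambda V_0$ carries the zero differential. Hence
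$$\text{the image of $N(X)$ in $\Lambda V\otimes\operatorname{Sym}^2U$ lies in }\Lambda V_0\otimes N(Y).\tag{10}$$

**Lemma 6.2.** *Let $X=Y\times\mathbb P^1$ and $L=L_Y\boxtimes\mathcal O(e)$, with $e\ge1$ and $u=h^0(L_Y)\ge2$. Then*
$$\theta(X)\le v\,2^{-u}+u^2(2e+1)\,2^{e+1}\big(u^5\theta(Y)\big)^{e/2}.$$

*Proof.* Write $V=U\otimes\mathbb C[x]_{\le e}$ with $U=H^0(L_Y)$. Restriction to the fibres $x=z$ gives a map
$$\Psi:N(X)\to\Lambda V\otimes\operatorname{Sym}^2U\otimes\mathbb C[z]_{\le2e}.$$
We bound its kernel and its image.

*The kernel.* On $\mathbb P^1$ let $\mathcal M=\ker(V\otimes\mathcal O\to U\otimes\mathcal O(e))\cong\mathcal O(-1)^{v-u}$. There is an exact sequence
$$0\to\Lambda\mathcal M\to\Lambda V\otimes\mathcal O\to\Lambda V\otimes U\otimes\mathcal O(e)\to\Lambda V\otimes\operatorname{Sym}^2U\otimes\mathcal O(2e).$$
Taking sections shows that $\ker\Psi$ embeds in $H^1(\Lambda\mathcal M)$. This has dimension at most $v\,2^{v-u}$.

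*The image.* Fix a basis of $\operatorname{Sym}^2U$. Let $W\subseteq\Lambda U$ be the graded subspace spanned by the coordinates of the elements of $N(Y)$ in this basis. Put $W^+=\Lambda^{\le3}U\wedge W$, and choose a graded complement $W^-$ to $W^+$ in $\Lambda U$. Then
$$\dim W^+\le u^3\dim W\le u^5\,2^u\,\theta(Y).$$

Choose distinct $z_0,\dots,z_e\in\mathbb C$, with Lagrange basis $\lambda_0,\dots,\lambda_e$ of $\mathbb C[x]_{\le e}$. Then $V=\bigoplus_iU\lambda_i$, so $\Lambda V=(\Lambda U)^{\otimes(e+1)}$. Let $g(z)\in\Lambda V\otimes\mathbb C[z]_{\le2e}$ be a coordinate of an element of $\operatorname{im}\Psi$.

For $z$ near $z_i$, apply (10) with
$$V_1=U\lambda_i,\qquad V_0(z)=\bigoplus_{j\ne i}U\cdot\Big(\lambda_j-\frac{\lambda_j(z)}{\lambda_i(z)}\lambda_i\Big).$$
It shows that $g$ is a section of the subbundle $\Lambda V_0(z)\wedge W_i$, where $W_i$ is $W$ placed in the $i$th tensor factor. Bases of $U$ and $W$ give a local frame of this subbundle, through the displayed decomposition.

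Each $\lambda_j(z)$ with $j\ne i$ vanishes at $z_i$. So modulo $(z-z_i)^4$, every frame element has its $i$th tensor factor in $W^+$. The same then holds for $g$.

Decompose $\Lambda V=(W^+\oplus W^-)^{\otimes(e+1)}$ into $2^{e+1}$ summands, indexed by the set $I$ of positions carrying $W^-$. The $I$-component of $g$ vanishes to order at least four at each $z_i$ with $i\in I$. Since $\deg g\le2e$, this component is zero unless $|I|\le e/2$.

Each summand with $|I|\le e/2$ has dimension at most $2^v(u^5\theta(Y))^{e/2}$. Multiplying by the number of summands and by $u^2(2e+1)$ bounds $\dim\operatorname{im}\Psi$, as required. ∎

**Proof of Theorem D(2).** Let $Y$ be a threefold, so that $t_1=(3-\sqrt3)/6<1/3$. For $t\ge1/3$, Proposition 4.3(c) gives $\kappa_1\le\exp(-cd)$. The terms with $t<1/3$ contribute at most $\exp(-cv)$ to $\theta(Y)$, by $k_{p,1}\le v\binom vp$ and the binomial tail bound. Hence $\theta(Y)\le\exp(-cd)$.

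On a product with $\mathbb P^1$, the bundle $L$ has the form required in Lemma 6.2, with $e$ of order $d$. Induction gives
$$\theta\big(Y\times(\mathbb P^1)^{n-3}\big)\le\exp(-cd^{\,n-2})\qquad(n\ge3).\tag{11}$$
Now $\sqrt v$ has order $d^{n/2}$, and $n-2\ge n/2$ for $n\ge4$. Lemma 6.1 proves the first assertion.

Next let $X=\mathbb P^n$ with $n\ge10$, and let $L=\mathcal O(d)$. Put $Y=(\mathbb P^1)^{n-3}$. Let $f:Y\to\mathbb P^n$ be the finite morphism given by $n+1$ general sections of $\mathcal O(1,\dots,1)$.

The length-two subschemes of $Y$ form a family of dimension $2n-6$. Failing to embed a given one is a condition of codimension $n$ on the sections. So the cokernel of $\mathcal O_{\mathbb P^n}\to f_*\mathcal O_Y$ is supported in dimension at most $n-6$. Therefore $V\to U=H^0(Y,f^*L)$ has cokernel of dimension $O(d^{n-6})$. By (10), the image of $N(\mathbb P^n)$ in $\Lambda V\otimes\operatorname{Sym}^2U$ has dimension at most
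$$2^{\dim V_0+\dim U}\,\theta(Y)=2^{\,v+O(d^{n-6})}\,\theta(Y).$$

The same bound holds for every translate of $f$ by $PGL_{n+1}$. Any two points of $\mathbb P^n$ lie in the image of some translate. Viewing $\operatorname{Sym}^2V$ as a space of sections on $\mathbb P^n\times\mathbb P^n$, we see that the resulting maps $\operatorname{Sym}^2V\to\operatorname{Sym}^2U$ have zero common kernel. At most $v^2$ of them suffice for this. By (11),
$$\theta(\mathbb P^n)\le v^2\,2^{O(d^{n-6})}\,\theta(Y)\le\exp(-cd^{\,n-5}).$$
Since $n-5\ge n/2$, Lemma 6.1 applies again. ∎
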